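\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lesssim}
\def\ges{\gtrsim}
\def\cB{{\mathcal B}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\weak{\rightharpoonup}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution for generic Schr\"odinger equations]
{Soliton resolution for generic nonlinear Schr\"odinger equations
with large magnetic potentials in three dimensions}
\author{Claude}
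\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the equation $i\partial_tu=Hu+f(|u|^2)u$ in $\R^3$, where
\[H=-\Delta+i(A\cdot\nabla+\nabla\cdot A)+V\]
has large smooth potentials of almost critical decay. For every $A$, and for
$V$ and $f$ generic in the sense of Baire, we prove soliton resolution in the
energy norm $\dot H^1\cap L^4$. If $f$ is defocusing, every $H^1$ solution is
asymptotic to the sum of a single standing wave and a free wave. For general
$f$ the same holds for every bounded solution from which no concentrated piece
escapes to infinity. No smallness, symmetry or repulsivity is assumed. The main
step is a rigidity theorem: generically, every localized solution which does
not radiate is a standing wave. To prove it we show that a fine ripple in $f$
and a fine bump in $V$ together turn any change of $|u|$ in time into a point
source of high frequency waves. A directed propagation estimate shows that the
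rest of the solution cannot cancel these waves.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we determine the long time behavior of large solutions to
\begin{equation}\label{eq:nls}
i\partial_tu=Hu+f(|u|^2)u,\qquad
H=-\Delta+i(A\cdot\nabla+\nabla\cdot A)+V=-\Delta+L
\end{equation}
in $\R^3$, for generic $V$ and $f$. The functions $A,V,f$ are real and smooth,
and for a fixed $0<\eps<\frac12$ they satisfy
\begin{align}
&|\partial^\alpha A(x)|+\la x\ra|\partial^\alpha V(x)|
\le C_\alpha\la x\ra^{-1-\eps-|\alpha|}\quad\text{for all }\alpha,\label{eq:ass1}\\
&f(0)=0,\qquad \sup_{s\ge0}|f^{(k)}(s)|\le C_k\quad\text{for all }k\ge1.\label{eq:ass2}
\end{align}
The magnetic potential $A$ is fixed throughout, and may be zero. The pairs
$(V,f)$ form a Fr\'echet space $\cP$, whose seminorms are the best constants in
these bounds. The equation is locally well-posed in $H^1$, and it conserves the
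mass $\|u\|_2^2$ and the energy
\[
E(u)=\la Hu,u\ra+\int F(|u|^2)\,dx,\qquad F(s)=\int_0^sf,
\]
see \cite{Kato,dB,Yaj}. In the defocusing case $f'\ge0$ all solutions are
therefore global and bounded in $H^1$. A {\em standing wave} is a solution
$e^{-i\omega t}Q(x)$ with $Q\in H^1$, so that
\begin{equation}\label{eq:Q}
HQ+f(|Q|^2)Q=\omega Q.
\end{equation}
We allow $Q=0$, and we also call $Q$ itself a standing wave. A solution is
{\em localized} if
\begin{equation}\label{eq:loc}
\sup_t\|u(t)\|_{H^1}<\infty,\qquad
\lim_{R\to\infty}\,\sup_t\|u(t)\|_{L^4(|x|>R)}=0.
\end{equation}
Free waves have this property. It only forbids concentrated pieces of $u$ from
moving off to infinity.

\begin{theorem}\label{thm:main}
There is a dense $G_\delta$ set $\cP_0\subset\cP$ such that the following holds
for all $(V,f)\in\cP_0$. Let $u\in C([0,\infty);H^1)$ solve \eqref{eq:nls}, and
assume either that $f'\ge0$ or that $u$ is localized. Then there are a solution
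$(Q,\omega)$ of \eqref{eq:Q}, a function $u_+\in H^1$, and a real $C^1$ function
$\theta$ with $\theta'(t)\to\omega$, such that
\begin{equation}\label{eq:resolution}
\lim_{t\to\infty}
\big\|u(t)-e^{-i\theta(t)}Q-e^{it\Delta}u_+\big\|_{\dot H^1\cap L^p}=0
\end{equation}
for all $2<p\le6$. Moreover, $E(u)=E(Q)+\|\nabla u_+\|_2^2$.
\end{theorem}

The condition $\inf f'>0$ defines an open subset of $\cP$ which contains the
cubic nonlinearity. For a generic member of this set, the theorem describes all
$H^1$ solutions. The operator $H$ may have any number of eigenvalues, and the
equation may have many stable and unstable standing waves. If $H$ is positive
there are none, and one obtains scattering.

\begin{cor}\label{cor:scatter}
Let $(V,f)\in\cP_0$ with $f'\ge0$, and suppose that $H\ge-c\Delta$ for some
$c>0$. Then for every $H^1$ solution, $e^{-it\Delta}u(t)$ converges in $H^1$ as
$t\to\infty$.
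\end{cor}

The hypothesis on $H$ is open in $V$, and by the diamagnetic and Hardy
inequalities it holds whenever $V\ge|A|^2$. It thus allows strong magnetic
fields and trapping potentials. Proofs of scattering by Morawetz estimates, as
in \cite{CCL}, require smallness or repulsivity instead.

For the linear equation, Erdo\u{g}an, Goldberg and Schlag \cite{EGS} obtained
global Strichartz and smoothing estimates for large $A$ and $V$ with the decay
rates \eqref{eq:ass1}. Linear estimates of this kind underlie the proofs of
\eqref{eq:resolution} for small solutions, see \cite{SW,TY,GNT,CM} for $A=0$ and
\cite{Koo} for the magnetic case. That it should hold for large solutions of
generic equations is a form of the soliton resolution conjecture, see Soffer
\cite{Sof} and Komech and Kopylova \cite{KKop}.

For large radial solutions it is known in several settings how to split off the
free wave. This was done by Tao \cite{Tao1} for the cubic equation in $\R^3$,
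with an error tending to zero in $\dot H^1$, and by Liu and Soffer \cite{LS} for
more general interactions. For defocusing equations with a potential in high
dimensions, Tao \cite{Tao2} showed that what remains approaches a compact
attractor. These results do not identify the remaining part, which could a
priori be a breather or move chaotically. It has been identified for fields
coupled to a nonlinear oscillator at a point \cite{KK}, and for solutions whose
spectrum in time is assumed to be compact \cite{Com}. To our knowledge,
Theorem~\ref{thm:main} is new for $A=0$ as well.

Our main task is thus to classify the possible limits of a solution. We call a
function $v\in L^\infty(\R;L^2)$ {\em nonradiating} if
\begin{equation}\label{eq:nonrad}
e^{-it\Delta}v(t)\weak0\quad\text{weakly in $L^2$ as }t\to\pm\infty.
\end{equation}

\begin{theorem}\label{thm:rigid}
For all $(V,f)$ in a dense $G_\delta$ subset of $\cP$, every localized
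nonradiating solution of \eqref{eq:nls} is a standing wave. In particular, this
holds for every solution on $\R$ whose orbit is precompact in $H^1$.
\end{theorem}

\begin{remark}
The result is limited in two ways. The theorems do not decide the conjecture for
any prescribed equation, such as the exactly cubic one. Also, except in
Corollary~\ref{cor:scatter}, we do not prove \eqref{eq:resolution} for $p=2$.
Some mass might spread out at sublinear speed while carrying no energy.
\end{remark}

That oscillations should be destroyed by radiation is the idea behind the Fermi
golden rule, see Sigal \cite{Sig} and \cite{SW}. There one perturbs a known
solution. Here the solution is unknown, and it may change completely when the
equation is changed. We therefore use an effect which can be computed locally
in space and time. Add $a\cos(\lambda s)$ to $f(s)$, and add to $V$ a bump of
height $a$ and width $\lambda^{-1}$ at a point $x_0$. Here $a$ is a large
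negative power of $\lambda$. The first term acts on a solution $v$ as a source
with phase $\lambda|v|^2$. Where $\nabla|v|^2\ne0$, its space and time
frequencies lie far from the characteristic paraboloid, and it emits nothing.
The bump, however, imprints spatial frequencies of size $\lambda$ on $|v|^2$,
and these cancel the spatial oscillation of the source. What is left is a point
source at $x_0$ of strength $a^2\lambda^{-4}$ and time frequency
$\lambda\partial_t|v|^2$. It radiates unless $\partial_t|v|^2$ vanishes.

The difficulty is that this source is extremely weak, and has to be separated
from the first order effects of the perturbation at all other times. We do this
by following each high frequency wave to infinity, either forward or backward in
time, in the direction which leads away from the origin. The device goes back to
Enss \cite{Enss}, and was used for nonlinear equations in \cite{Tao1}. As in
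\cite{EGS}, the magnetic term does not become small at high frequency, and one
has to exploit the direction of propagation. We remove it along outgoing and
incoming rays by modifiers of Isozaki--Kitada type \cite{IK}.

The plan of the paper is the following. Section~\ref{sec:setup} shows that
limits of solutions are nonradiating, and reduces Theorem~\ref{thm:rigid} to the
statement that $|v|$ is independent of time. Section~\ref{sec:directed} contains
the linear estimate. In Section~\ref{sec:far} we use it to prove decay in $x$
and asymptotic compactness. In Section~\ref{sec:high} we show that the high
frequencies of a nonradiating solution are controlled locally in time.

Theorem~\ref{thm:rigid} is proved in Section~\ref{sec:rigid}. In
Section~\ref{sec:standing} we rule out a slow drift among standing waves, and
complete the proof of Theorem~\ref{thm:main}. The appendix constructs the
correctors needed in Section~\ref{sec:rigid}.

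\section{The basic setup}\label{sec:setup}

We write $D=-i\nabla$, $D_t=-i\partial_t$ and $\cN(u)=f(|u|^2)u$, so that
$|\cN(u)|\les|u|^3$ and $|\cN'(u)|\les|u|^2$. In mixed norms the time variable
comes first. From now on a {\em solution} is a distributional solution in
$L^\infty H^1$. It is weakly continuous in $H^1$ and uniformly continuous in
$L^2\cap L^4$. Fix an even $\varphi\in C_c^\infty(-2,2)$ with $\varphi=1$ on
$[-1,1]$, and let
\[
\Pi_{\le N}=\varphi(|D|/N),\qquad \Pi_{>N}=1-\Pi_{\le N},\qquad
\Pi_N=\Pi_{\le N}-\Pi_{\le N/2}.
\]
We use the endpoint Strichartz estimate \cite{KT} in the form
\begin{equation}\label{eq:strich}
\|z\|_{L^\infty L^2\cap L^2L^6}\les
\|z(t_0)\|_2+\|(i\partial_t+\Delta)z\|_{L^1L^2+L^2L^{6/5}}.
\end{equation}

Let $\kappa=\eps/4$, and define $q>6$ by $3(\frac12-\frac1q)=1+\kappa$. Put
$X=L^4+L^q$ and $Y=L^{4/3}\cap L^{q'}$. The dispersive estimate and H\"older's
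inequality give
\begin{align}
\|e^{it\Delta}\|_{Y\to X}&\les\min(|t|^{-3/4},|t|^{-1-\kappa})\in L^1(\R),
\label{eq:disp}\\
\|\cN(u)\|_Y&\les\|u\|_{L^4\cap L^{p_0}}^2\|u\|_X,\qquad
p_0=2q/(q-2)\in(2,3).\label{eq:product}
\end{align}
Since $\la x\ra^{-1-\eps/2}L^2\subset Y$, the function $Lu+\cN(u)$ is bounded in
$Y$ for any solution $u$. Hence for a Schwartz function $\phi$, uniformly in
$t_0$ and over the translates of $\phi$,
\begin{equation}\label{eq:cook}
\Big|\frac{d}{dt}\la u(t_0+t),e^{it\Delta}\phi\ra\Big|\les\la t\ra^{-1-\kappa}.
\end{equation}
In particular $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H^1$ as
$t\to\infty$. A nonradiating solution satisfies
\begin{equation}\label{eq:past}
v(t)=-i\int_{-\infty}^te^{i(t-s)\Delta}\big(Lv+\cN(v)\big)(s)\,ds
\quad\text{in }X.
\end{equation}

\begin{lemma}\label{lem:limits}
Let $u$ be a solution on $[0,\infty)$. Let $t_n\to\infty$, and let either
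$x_n=0$ or $|x_n|\to\infty$. Along a subsequence,
$u(t_n+t,x_n+\cdot)\weak v(t)$ in $H^1$ for every $t\in\R$. The limit is a
nonradiating solution of \eqref{eq:nls}, with $L$ replaced by $0$ in the second
case.
\end{lemma}

\begin{proof}
The Arzel\`a--Ascoli and Rellich theorems give a limit which solves the
equation. Let $\phi_n=\phi(\cdot-x_n)$. By \eqref{eq:cook}, the number
$\la u(t_n+t),e^{it\Delta}\phi_n\ra$ is within $O(\la t\ra^{-\kappa})$ of
$\la e^{it_n\Delta}u_+,\phi_n\ra$ if $t\ge0$, and of
$\la e^{it_n\Delta}u(0),\phi_n\ra$ if $-t_n\le t\le0$. Both tend to zero, since
free $H^1$ waves tend to zero in $L^4$. Thus
$\la v(t),e^{it\Delta}\phi\ra=O(\la t\ra^{-\kappa})$.
\end{proof}

\begin{lemma}\label{lem:defoc}
If $f'\ge0$, then every solution on $[0,\infty)$ is localized.
\end{lemma}

\begin{proof}
Suppose not. The sum of $\|u\|_{L^4}^2$ over a tiling by unit cubes is
$\les\|u\|_{H^1}^2$. So there are $t_n\to\infty$ and unit cubes, centered at
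points $x_n$ with $|x_n|\to\infty$, on which the $L^4$ norm of $u(t_n)$ is
bounded below. Lemma~\ref{lem:limits} yields a nonradiating solution $v\ne0$ of
$i\partial_tv+\Delta v=\cN(v)$. By uniqueness in $L^\infty H^1$ \cite{Kato}, it
is continuous in $H^1$. Since $sf(s)\ge F(s)$, the interaction Morawetz
inequality \cite{CKSTT} gives $v\in L^4(\R\times\R^3)$. Therefore $v(t)\to0$ in
$L^4\cap L^{p_0}$ as $t\to-\infty$. For large $T$, \eqref{eq:past},
\eqref{eq:disp} and \eqref{eq:product} show that $\sup_{t\le-T}\|v(t)\|_X$ is at
most half of itself. By conservation of mass $v=0$, a contradiction.
\end{proof}

We recall three facts about $H+W$ for real $W\in L^{3/2}\cap L^\infty$.
First, it has no positive eigenvalues. This is the theorem of Koch and Tataru
\cite{KochT}, which in $\R^3$ allows short-range gradient terms together with
potentials in $L^2$. Second, its eigenfunctions span a space of finite
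dimension, because the form of $L+W$ is compact on $\dot H^1$. Third, by unique
continuation no eigenfunction vanishes on an open set. By elliptic regularity a
standing wave lies in $H^k$ for all $k$, and so $\omega\le0$ if $Q\ne0$.

\begin{lemma}\label{lem:static}
A bounded solution $v$ on $\R$ for which $|v|$ is independent of $t$ is a
standing wave.
\end{lemma}

\begin{proof}
We have $v(t)=e^{-it(H+W)}v(0)$ with $W=f(|v|^2)$. No mass leaves for infinity,
so by the RAGE theorem $v(0)$ lies in the span of the eigenfunctions. If
$v\ne0$, then $v=\sum_{j=1}^ne^{-i\omega_jt}\phi_j$ with
$\omega_1<\dots<\omega_n$ and $\phi_j\ne0$. If $n>1$, the coefficient of
$e^{i(\omega_n-\omega_1)t}$ in $|v|^2$ is $\phi_1\overline{\phi_n}$, and it must
vanish. This contradicts unique continuation.
\end{proof}

\section{The directed propagation estimate}\label{sec:directed}

This section is linear. Let $S^{j,l}$ be the class of symbols with
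\[
|\partial_x^\alpha\partial_\xi^\beta p|\les
\la\xi\ra^{j-|\beta|}\la x\ra^{l-|\alpha|},
\]
and let $\Psi^{j,l}$ be the class of operators $p(x,D)$. We use the standard
calculus \cite{Cordes}. Composition corresponds to the product of symbols, and
left and right quantization agree, up to errors which are of one order lower in
both indices. Operators in $\Psi^{0,0}$ are bounded on $W^{s,p}$ for
$1<p<\infty$, and their kernels decay rapidly away from the diagonal.

Fix $0<\nu\le1$. The constants in this section may depend on $\nu$. Let
\[
\vartheta(x,\xi)=\frac{x\cdot\xi}{\la x\ra|\xi|}.
\]
Where $\pm\vartheta\ge-\frac34$ we have
$\la x\pm s\xi\ra\ges\la x\ra+s|\xi|$ for $s\ge0$. Using a cut-off in
$\vartheta$ and $|\xi|$, we thus find real symbols $\phi_\pm\in S^{0,-\eps}$ with
\[
\phi_\pm(x,\xi)=\mp\int_0^\infty A(x\pm s\xi)\cdot\xi\,ds
\quad\text{on}\quad
\Gamma_\pm=\{\pm\vartheta\ge-\tfrac12,\ |\xi|\ge\nu\}.
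\]
Then $\xi\cdot\nabla_x\phi_\pm=A\cdot\xi$ on $\Gamma_\pm$. Let $J_\pm$ have the
symbol $e^{-i\phi_\pm}$. The calculus gives
\begin{equation}\label{eq:conj}
J_\pm H+\Delta J_\pm=B_\pm+C_\pm,\qquad C_\pm\in\Psi^{0,-2},
\end{equation}
where $B_\pm$ is the right quantization of
$b_\pm=2(\xi\cdot\nabla_x\phi_\pm-A\cdot\xi)e^{-i\phi_\pm}$. This symbol vanishes
on $\Gamma_\pm$. Next write $1-\varphi(|\xi|/\nu)=q_++q_-$, with
$q_\pm\in S^{0,0}$ supported in $\{\pm\vartheta\ge-\frac14,\ |\xi|\ge\nu\}$. Let
$P_\pm$ have the symbol $p_\pm=q_\pm e^{i\phi_\pm}$. Then
\[
K:=\Pi_{>\nu}-P_+J_+-P_-J_-\in\Psi^{-1,-1}.
\]
Define the directed Duhamel operators
\[
\cG_\pm G(t)=\pm i\int_0^\infty P_\pm e^{\mp i\tau\Delta}G(t\pm\tau)\,d\tau.
\]

Suppose that $z\in L^\infty(\R;L^2)$ solves
$(i\partial_t-H)z=G\in L^\infty L^{6/5}$, and that
$e^{-it\Delta}z(t)\weak z_\pm$ as $t\to\pm\infty$. Since
$J_\pm-1\in\Psi^{0,-\eps}$, the function $J_\pm z$ has the same weak limits. By
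\eqref{eq:conj} it solves the free equation with source
$B_\pm z+C_\pm z+J_\pm G$. Duhamel's formula from $t=\pm\infty$ gives, in the
sense of distributions,
\begin{equation}\label{eq:rep}
\Pi_{>\nu}z=Kz+\sum_\pm\Big[P_\pm e^{it\Delta}z_\pm
+\cG_\pm\big(B_\pm z+C_\pm z+J_\pm G\big)\Big].
\end{equation}
If $z$ is given only for $t\ge0$, then \eqref{eq:rep} holds there with
$z_-=J_-z(0)$, the functions $z$ and $G$ being extended by zero.

In the next two statements $\Pi_\mu$ may be replaced by $\Pi_{\le1}$ when
$\mu=1$.

\begin{lemma}\label{lem:kernel}
\begin{enumerate}
\item[(a)] There is $c_0>0$ such that for $\mu\ge1$, $\tau\ge0$ and
$\la y\ra\le c_0(\la x\ra+\mu\tau)$, the kernel of
$P_\pm e^{\mp i\tau\Delta}\Pi_\mu$ at $(x,y)$ is
$O(\mu^{-k}(\la x\ra+\mu\tau)^{-k})$ for every $k$.
\item[(b)] $\la x\ra^k\cG_\pm B_\pm$ maps $L^\infty L^2$ to $L^\infty H^k$ for
every $k$.
\item[(c)] $P_-e^{it\Delta}$ and $(P_+-\Pi_{>\nu})e^{it\Delta}$ tend strongly to
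zero on $L^2$ as $t\to+\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two signs are symmetric, and we take the upper one. In (a) and (b) the phase
is $(x-y)\cdot\xi+\tau|\xi|^2$, with gradient $\zeta=x-y+2\tau\xi$. On the
support of $p_+$ we have
$\la x+2\tau\xi\ra\ge\frac12(\la x\ra+\tau|\xi|)$. Hence
$|\zeta|\ges\la x\ra+\mu\tau$ in (a). In (b) the amplitude is
$p_+(x,\xi)b_+(y,\xi)$. On its support $\vartheta(y,\xi)\le-\frac12$, so
\[
|\zeta|\ge\zeta\cdot\xi/|\xi|\ge-\tfrac14\la x\ra+\tfrac12\la y\ra+2\tau|\xi|,
\qquad |\zeta|\ge\la x\ra-\la y\ra-2\tau|\xi|.
\]
Adding three times the first inequality to the second gives
$|\zeta|\ges\la x\ra+\la y\ra+\tau|\xi|$. In both cases each integration by
parts in $\xi$ gains $(|\xi||\zeta|)^{-1}$. This proves (a) and (b).

By (a), $P_-e^{it\Delta}$ tends to zero on compactly supported functions, and
hence on $L^2$. The second claim in (c) follows, since
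$P_++P_--\Pi_{>\nu}\in\Psi^{0,-\eps}$.
\end{proof}

For $\eta>0$ we measure sources in the norm
\[
\|G\|_{\cY_\eta}=\|G\|_{L^\infty L^{6/5}}
+\sup_{R\ge1}\,\sup_{|I|=R}R^\eta\|G\|_{L^2(I;L^{6/5}(|x|>R))},
\]
where $I$ ranges over time intervals. By H\"older's inequality,
\begin{equation}\label{eq:weightY}
\|\la x\ra^{-2}z\|_{\cY_{1/2}}\les\|z\|_{L^\infty L^2},\qquad
\|\la x\ra^{-2}G\|_{\cY_1}\les\|G\|_{L^\infty L^{6/5}}.
\end{equation}
To localize in time we use the weights
\begin{equation}\label{eq:m}
m(t,x)=\Big(1+\frac{\Lambda(|t|-\delta)_+}{\la x\ra}\Big)^{-n},
\qquad\Lambda\ge0,\quad\delta>0.
\end{equation}
The choice $\Lambda=0$ gives $m=1$. One checks directly that
\begin{equation}\label{eq:temperate}
m(t,x)\le m(s,y)\Big(1+\frac{\la x\ra+\Lambda|t-s|}{\la y\ra}\Big)^n.
\end{equation}
In particular $m(t,x)\les m(t,y)\la x-y\ra^n$. By a decomposition into unit
cubes, operators in $\Psi^{0,0}$ are therefore bounded for the norms
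$\|m\,\cdot\,\|_{L^\infty L^p}$, $1<p<\infty$, and $\|m\,\cdot\,\|_{\cY_\eta}$,
uniformly in $\Lambda$. Powers of $\la x\ra$ may be included in the weight.

\begin{prop}\label{prop:directed}
Let $0<\gamma<\eta/(1+2\eta)$. There is $c>0$ such that for all
$\mu\ge\max(1,\Lambda)$
\begin{equation}\label{eq:directed}
\|\la x\ra^cm\,\cG_\pm\Pi_\mu G\|_{L^\infty L^2}
\les\mu^{-\gamma}\|mG\|_{\cY_\eta},
\end{equation}
with a constant independent of $\Lambda$. Moreover,
\begin{equation}\label{eq:Hk}
\|\cG_\pm G\|_{L^\infty H^k}\les\sum_{|\alpha|\le k}\|\partial_x^\alpha G\|_{\cY_\eta},
\end{equation}
and for $G\in\cY_\eta$ the set $\{\cG_\pm G(t):t\in\R\}$ is precompact in $L^2$.
\end{prop}

\begin{proof}
Let $\|mG\|_{\cY_\eta}=1$. Fix $t$ and a dyadic $R\ge1$, and restrict the output
to $R\le\la x\ra<2R$. Split $G(t\pm\tau,y)$ according to whether
$\la y\ra\le c_0(R+\mu\tau)$ or not. In the first region the ratio of weights in
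\eqref{eq:temperate} is $\les(R+\mu\tau)^n$. By Lemma~\ref{lem:kernel}(a), this
region contributes $O((\mu R)^{-1})$.

In the second region $m(t,x)\les m(t\pm\tau,y)$, because $\Lambda\le\mu$. Split
it into shells $\la y\ra\sim R'$, with $R'\ges R$ dyadic. On such a shell
$\tau\les R'/\mu$. By \eqref{eq:strich} and the two parts of the $\cY_\eta$ norm,
the total contribution is at most a constant times
\[
\sum_{R'\ges R}\min\big((R'/\mu)^{1/2},(R')^{-\eta}\big)
\le\mu^{-\gamma}\sum_{R'\ges R}(R')^{\gamma-\eta(1-2\gamma)}.
\]
The last exponent is negative, and we call it $-2c$. Multiplying by $R^c$ and
summing in $R$ proves \eqref{eq:directed}.

Summation in $\mu$ with $m=1$ gives \eqref{eq:Hk} for $k=0$. The general case
follows from the Leibniz rule, since the $x$-derivatives of $p_\pm$ have the
same support properties. Finally, the series in $\mu$ converges uniformly in
$t$, and each term is bounded in $\la x\ra^{-c}L^2\cap H^1$. This gives the
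precompactness.
\end{proof}

\section{Large distances}\label{sec:far}

A localized solution satisfies, for some integers $M$ and $R_0$,
\begin{equation}\label{eq:class}
\|f'\|_\infty\le M,\qquad\|u\|_{L^\infty H^1}\le M,\qquad
\|u\|_{L^\infty L^4(|x|>R_0)}\le c_M,
\end{equation}
where $c_M>0$ is the constant of the next lemma. Put $\eta_0=\kappa/8$.

\begin{lemma}\label{lem:decay}
For each $M$ there is $c_M>0$ with the following property. Let $u$ be a solution
on $[0,\infty)$, or a nonradiating solution on $\R$, which satisfies
\eqref{eq:class}. Then there is $g\in L^2_t$ such that for all $R\ge1$ and all
time intervals $I$ of length $R$,
\begin{align}
\|u\|_{L^2(I;L^6(|x|>R))}&\le C,\label{eq:ext1}\\
\|u(t)\|_{L^6(|x|>R)}^2&\le g(t)+CR^{-2\eta_0}.\label{eq:ext2}
\end{align}
In the nonradiating case one can take $g=0$, and also $|u|\le C$. In that case,
for fixed $M$ and $R_0$, the constant is uniform for $(V,f)$ in bounded subsets
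of $\cP$.
\end{lemma}

\begin{proof}
By interpolation with $L^2$, a small $c_M$ makes $u$ small in
$L^{p_0}\cap L^4$ on $|x|>R_0$. We may assume $R\ge2R_0$. Let $\chi_R$ be a
smooth cut-off to $|x|>R/2$ which equals one for $|x|>R$. Then
\[
(i\partial_t+\Delta)(\chi_Ru)=[\Delta,\chi_R]u+\chi_RLu+f(|u|^2)\chi_Ru.
\]
The first two terms are $O(R^{-1})$ in $L^\infty L^2$. In the last, $f(|u|^2)$
is small in $L^\infty L^{3/2}$ on the support of $\chi_R$. So \eqref{eq:strich}
gives \eqref{eq:ext1}.

Next we control the large values of $u$. Apply \eqref{eq:rep} with $z=u$ and
$\nu=1$, and let $u_*=\sum_\pm P_\pm e^{it\Delta}z_\pm$. This function lies in
$L^2L^6\cap L^\infty H^1$, and it vanishes in the nonradiating case. We claim
that
\begin{equation}\label{eq:bounded}
|u-u_*|\le C_1.
\end{equation}
The terms $\Pi_{\le1}u$, $Ku$ and $\cG_\pm B_\pm u$ are bounded in $H^2$. The
remaining source $C_\pm u+J_\pm\cN(u)$ is bounded in
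$L^2\cap W^{1,6/5}\cap W^{1,q'}$, and by interpolation in $W^{7/8,24/19}$. The
dispersive estimate and Sobolev embedding give
\[
\|P_\pm e^{\mp i\tau\Delta}\|_{W^{7/8,24/19}\to L^\infty}\les\tau^{-7/8},\qquad
\|P_\pm e^{\mp i\tau\Delta}\|_{W^{1,q'}\to L^\infty}\les\tau^{-1-\kappa}.
\]
Integration in $\tau$ proves \eqref{eq:bounded}.

Now let $d(R,t)=\|1_{|x|>R}\,u(t)\|_X$ and $N=R^{1/4}$. We have
$\|\Pi_{>N}u\|_4\les N^{-1/4}$. Write $\Pi_{\le N}u(t)$ by the free Duhamel
formula from time $0$, or by \eqref{eq:past}. By \eqref{eq:disp}, the times
$s<t-N$ contribute $O(N^{-\kappa})$ in $X$. For $t-s\le N$, the kernel of
$e^{i(t-s)\Delta}\Pi_{\le N}$ is $O(|x-y|^{-10})$ when $|x-y|\ge R/2$, since
$N^2=R^{1/2}$. So the part of the source in $|y|\le R/2$ contributes
$O(R^{-1})$. On $|y|>R/2$ the $Y$ norm of $Lu$ is $O(R^{-\eps/2})$, and we
estimate $\cN(u)$ there by \eqref{eq:product}. If $c_M$ is small, we arrive at
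\[
d(R,t)\le g_0(t)+CR^{-2\eta_0}+\int\ell(t-s)\,d(R/2,s)\,ds,\qquad
\ell\ge0,\quad\|\ell\|_1\le\tfrac12.
\]
Here $g_0=C\|e^{it\Delta}u(0)\|_6\in L^2_t$, or $g_0=0$ in the nonradiating
case. Iterating until the radius drops below $2R_0$ gives
$d(R,t)\le g_1(t)+CR^{-2\eta_0}$, with $\|g_1\|_2\le2\|g_0\|_2$.

Where $|u|>2C_1$ we have $|u|\le2|u_*|$. Split the rest of $1_{|x|>R}\,u$ into
an $L^4$ part and an $L^q$ part, each dominated by $\min(|u|,2C_1)$ and of norm
$\les d(R,t)$. Interpolate the first with $L^\infty$ and the second with $L^2$.
Their $L^6$ norms are $\les d^{2/3}$ and $\les d^{1/(1+\kappa)}$. As $d$ and
$\|u_*\|_6$ are bounded,
\[
\|u(t)\|_{L^6(|x|>R)}^2\les\|u_*(t)\|_6+d(R,t).
\]
This is \eqref{eq:ext2}.
\end{proof}

\begin{prop}\label{prop:compact}
Let $u\in C([0,\infty);H^1)$ be a localized solution, and let
$r(t)=u(t)-e^{it\Delta}u_+$. Every sequence $t_n\to\infty$ has a subsequence
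along which $r(t_n)\to v(0)$ in $\dot H^1\cap L^4$, where $v$ is a localized
nonradiating solution. Moreover,
\begin{equation}\label{eq:energy}
E(v(0))=E(u)-\|\nabla u_+\|_2^2.
\end{equation}
\end{prop}

\begin{proof}
The function $z=\nabla u$ solves
$(i\partial_t-H)z=[\nabla,L]u+\nabla\cN(u)$, and $z_+=\nabla u_+$. We may assume
$g>0$ in \eqref{eq:ext2}. Define $R(t)$ by $R(t)^{-2\eta_0}=g(t)$, and write the
source as $G_1+G_2$ with $G_2=1_{|x|>R(t)}\nabla\cN(u)$. By \eqref{eq:ext2},
$\|G_2(t)\|_{6/5}\les g(t)$, so $G_2\in L^2L^{6/5}$. For $R<R(t)$ we have
$\|u(t)\|_{L^6(|x|>R)}\les R^{-\eta_0}$. Together with \eqref{eq:ext1} and
\eqref{eq:weightY}, this shows that $G_1\in\cY_{\eta_0}$.

Now use \eqref{eq:rep}. The terms $Kz$ and $\cG_\pm(B_\pm z+C_\pm z+J_\pm G_1)$
have precompact range in $L^2$, by Lemma~\ref{lem:kernel}(b) and
Proposition~\ref{prop:directed}. By \eqref{eq:strich}, $\cG_+J_+G_2(t)\to0$,
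while $\cG_-J_-G_2(t)$ is $P_-e^{it\Delta}$ applied to a function of $t$ which
converges in $L^2$. Lemma~\ref{lem:kernel}(c) now shows that
$\Pi_{>\nu}\nabla r(t_n)$ is precompact. Since
$\|\Pi_{\le\nu}\nabla r\|_2\les\nu$ and $\nu$ is arbitrary, $r(t_n)$ is
precompact in $\dot H^1$. Being bounded in $L^2$, it is also precompact in $L^4$.

Lemma~\ref{lem:limits} identifies the limit, and \eqref{eq:loc} passes to weak
limits. Finally, $e^{it\Delta}u_+$ tends to zero weakly in $H^1$ and strongly in
$L^4$, and the form of $L$ is weakly continuous on $H^1$. This gives
\eqref{eq:energy}.
\end{proof}

\section{High frequencies}\label{sec:high}

Solutions which do not radiate are expected to be smooth, compare
\cite{Tao1,HR}. We need a version of this fact which tolerates a rough source
and is local in time. By Lemma~\ref{lem:decay}, a localized nonradiating
solution satisfies
\begin{equation}\label{eq:B}
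\|v\|_{L^\infty(L^2\cap L^\infty)}\le C,\qquad
\|v\|^2_{L^4(I;L^6(|x|>R))}\le CR^{-\eta_0}\quad\text{for }|I|=R\ge1.
\end{equation}
For any function with these bounds,
\begin{equation}\label{eq:BY}
\big\||v|^2z\big\|_{\cY_{\eta_0}}\les\|z\|_{L^\infty L^2}.
\end{equation}
We use the space-time mollifiers $\cM_N=\Pi_{\le N}\,\varphi(D_t/N^3)$.

\begin{prop}\label{prop:high}
Let $v$ be a nonradiating function which satisfies \eqref{eq:B} and
\[
(i\partial_t-H)v=\cN(v)+S_1+S_2,
\]
where $S_1,S_2$ are supported in $|x|\le R_1$. Let $N\ge2$ and $\delta>0$.
Assume that $|\partial_{t,x}^\alpha S_1|\le C_\alpha N^{|\alpha|}$ and
$|S_2|\le C$ at all times, and that
\[
\|S_2(t)\|_{15/14}\le\sigma\quad\text{for }|t|\le2\delta.
\]
Then for every $k$,
\[
\|(1-\cM_{N^2})v(t)\|_2\les\sigma+N^{-k}\quad\text{for }|t|\le\delta.
\]
The implicit constant depends on $k,\delta,R_1$ and the constants in the
hypotheses, but not on $N$ or $\sigma$. It is uniform on bounded subsets of
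$\cP$.
\end{prop}

\begin{proof}
Let $m$ be the weight \eqref{eq:m} with $\Lambda=N$ and $n=k$. Since
$m\les N^{-k}$ for $|t|\ge2\delta$ and $|x|\le R_1$,
\begin{equation}\label{eq:mS}
\|\la x\ra^2mS_2\|_{L^\infty L^{15/14}}\les\sigma+N^{-k}.
\end{equation}
Put $\gamma_0=\eta_0/2$ and fix an integer $j_0\ge k/\gamma_0$. For
$0\le j\le j_0$ let
\[
N_j=N^{1+j/j_0},\qquad v_j=\cM_{N_j}v,\qquad z_j=v-v_j,\qquad
e_j=\|mz_j\|_{L^\infty L^2}.
\]
Since $e_0\les1$, and $m=1$ for $|t|\le\delta$, it suffices to prove
\begin{equation}\label{eq:step}
e_{j+1}\les N^{-\gamma_0}e_j+\sigma+N^{-k}.
\end{equation}

We have $|\partial_x^\alpha v_j|\les N_j^{|\alpha|}\,\Phi*|v|$, where $\Phi$ is
a rapidly decreasing space-time kernel of bounded $L^1$ norm, and $\Phi*|v|$
again satisfies \eqref{eq:B}. As $\cN$ vanishes to third order at the origin,
\eqref{eq:BY} gives
\begin{equation}\label{eq:Nbounds}
\|\partial_x^\alpha\cN(v_j)\|_{\cY_{\eta_0}}\les N_j^{|\alpha|},\qquad
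\|m(\cN(v)-\cN(v_j))\|_{\cY_{\eta_0}}\les e_j.
\end{equation}
Split $z_{j+1}$ into its high space and high time frequencies:
\[
z_{j+1}=\Pi_{>N_{j+1}}v+\big(1-\varphi(D_t/N_{j+1}^3)\big)\Pi_{\le N_{j+1}}v.
\]

\medskip{\em Space frequencies.}
Insert $v=v_j+z_j$ on the right of \eqref{eq:rep}, with $\nu=1$ and $z_\pm=0$.
We obtain
\[
v=v_{\rm s}+K\Pi_{>N_j}z_j
+\sum_\pm\cG_\pm\Pi_{>N_j}\Big(C_\pm z_j+J_\pm\big(\cN(v)-\cN(v_j)\big)+J_\pm S_2\Big).
\]
Here $v_{\rm s}$ collects $\Pi_{\le1}v$, the terms $\cG_\pm B_\pm v$, the terms
which contain only $v_j$ or $S_1$, and those in which $\Pi_{\le N_j}$ replaces
$\Pi_{>N_j}$. By Lemma~\ref{lem:kernel}(b), \eqref{eq:Hk} and
\eqref{eq:Nbounds}, we have $\|v_{\rm s}\|_{L^\infty H^l}\les N_j^l$ for every
$l$. Hence $\Pi_{>N_{j+1}}v_{\rm s}=O(N^{-k})$ in $L^\infty L^2$.

In the weighted norm, the term with $K$ is $O(N^{-1}e_j)$. The first two sources
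contribute $O(N^{-\gamma_0}e_j)$, by \eqref{eq:directed}, \eqref{eq:weightY} and
\eqref{eq:Nbounds}. For the last one, let $\widetilde\Pi_\mu$ be a slightly wider
projection with $\Pi_\mu=\Pi_\mu\widetilde\Pi_\mu$. Bernstein's inequality,
\eqref{eq:weightY} and \eqref{eq:mS} give
\[
\|m\widetilde\Pi_\mu J_\pm S_2\|_{\cY_1}\les\mu^{3/10}(\sigma+N^{-k}).
\]
Now apply \eqref{eq:directed} with $\eta=1$ and $\frac3{10}<\gamma<\frac13$, and
sum in $\mu$.

\medskip{\em Time frequencies.}
By the equation, the second part of $z_{j+1}$ equals
\[
-D_t^{-1}\big(1-\varphi(D_t/N_{j+1}^3)\big)\Pi_{\le N_{j+1}}
\big[Hv+\cN(v)+S_1+S_2\big].
\]
Each time derivative of $Hv_j+\cN(v_j)+S_1$ costs at most $N_j^3$, so these
terms contribute $O(N^{-k})$. The multiplier in time has a kernel of $L^1$ norm
$O(N_{j+1}^{-3})$, which decays rapidly on the scale $N_{j+1}^{-3}$. By
\eqref{eq:temperate} it obeys the same bound in the weighted norm. Thus
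$Hz_j+\cN(v)-\cN(v_j)$ contributes $O(N_{j+1}^{-1}e_j)$. By Bernstein's
inequality, $S_2$ contributes $O(\sigma+N^{-k})$. This proves \eqref{eq:step}.
\end{proof}

\begin{cor}\label{cor:smooth}
Localized nonradiating solutions are smooth, with bounded derivatives. Given $M$
and $R_0$, every point of $\cP$ has a neighborhood on which the nonradiating
solutions obeying \eqref{eq:class} are uniformly bounded in $C^{10}(\R^4)$,
satisfy \eqref{eq:B} uniformly, and tend uniformly to zero as $|x|\to\infty$.
\end{cor}

\begin{proof}
Apply the proposition with $S_1=S_2=0$ to all time translates of $v$. We get
$\|(1-\cM_N)v\|_{L^\infty L^2}\les N^{-k}$ for all $k$, so every derivative of
$v$ lies in $L^\infty L^2$. These bounds and those of Lemma~\ref{lem:decay} are
uniform on bounded subsets of $\cP$, and in particular along convergent
sequences. As $\cP$ is metrizable, each of them is locally uniform. The
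pointwise decay follows from \eqref{eq:ext2} and the $C^1$ bound.
\end{proof}

\section{The rigidity theorem}\label{sec:rigid}

Let $M,R_0,l$ be positive integers, let $x_0\in\mathbb Q^3$, and let $s_0>5/l$
be rational. Denote by $\cB=\cB(M,R_0,l,x_0,s_0)$ the set of $(V,f)$ for which
there is a nonradiating solution $v$ obeying \eqref{eq:class} whose density
$\rho=|v|^2$ satisfies
\begin{equation}\label{eq:bad}
\begin{aligned}
&|\rho-s_0|\le1/l,\quad|\partial_t\rho|\ge1/l,\quad|\partial_t^2\rho|\ge1/l
&&\text{at }(0,x_0),\\
&|\nabla\rho(0,x)|\ge1/l&&\text{whenever }|\rho(0,x)-s_0|<4/l.
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:bad}
The sets $\cB$ are closed. If $(V,f)$ lies in none of them, then every localized
nonradiating solution is a standing wave.
\end{lemma}

\begin{proof}
Take a convergent sequence in $\cB$. By Corollary~\ref{cor:smooth}, a subsequence
of the corresponding solutions converges in $C^2_{\rm loc}$. The limit is
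nonradiating because \eqref{eq:cook} holds uniformly, and it inherits
\eqref{eq:class} and \eqref{eq:bad}.

Let $v$ be a localized nonradiating solution which is not a standing wave. By
Lemma~\ref{lem:static}, $\partial_t\rho\not\equiv0$. Since $\rho$ is bounded,
$\partial_t\rho\,\partial_t^2\rho\not\equiv0$ as well. After a time translation,
the open set $O=\{x:(\partial_t\rho\,\partial_t^2\rho)(0,x)\ne0\}$ is nonempty.
We can choose the translation so that $\nabla\rho(0,\cdot)\not\equiv0$ on $O$.
Indeed, otherwise $\nabla\rho=0$ on the open subset of space-time where
$\partial_t\rho\,\partial_t^2\rho\ne0$, so this product is locally constant in
$x$ there. By connectedness $O=\R^3$. Then $\rho(0,\cdot)$ is constant and hence
zero, which is impossible where $\partial_t\rho\ne0$.

It follows that $\rho(0,O)$ contains an interval. Since $\rho(0,x)\to0$ at
infinity, Sard's theorem shows that the regular values of $\rho(0,\cdot)$ are
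open and dense in $(0,\infty)$. So $\rho(0,x_0)$ is a positive regular value for
some rational $x_0\in O$. Now \eqref{eq:bad} holds for large $l$ and a suitable
$s_0$.
\end{proof}

By Baire's theorem, Theorem~\ref{thm:rigid} follows once we show that $\cB$ has
empty interior. For the rest of this section we suppose that $(V,f)$ is an
interior point. The symbols $H$ and $\cN$ always refer to this pair. Fix a
neighborhood of it which lies in $\cB$ and on which Corollary~\ref{cor:smooth}
applies. Let $C_0\ge2$ be a strict upper bound there for $\|\rho\|_{C^2}+1$.

Choose $\beta\in C_c^\infty(s_0-3/l,s_0+3/l)$ with $\beta=1$ on
$[s_0-2/l,s_0+2/l]$, and $\chi\in C_c^\infty(\R^3)$ with $\chi=1$ near $x_0$,
both real. Let $\psi$ be a real radial Schwartz function such that
$\hat\psi(\xi)=\int e^{-iy\cdot\xi}\psi(y)\,dy$ has compact support in
$\R^3\setminus\{0\}$ and equals one for $1/(2l)\le|\xi|\le C_0$. Put
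$a=\lambda^{-k_0}$, $y=\lambda(x-x_0)$, and
\[
V_1(x)=a\,\chi(x)(\Delta\psi)(y),\qquad f_1(s)=a\,\beta(s)\cos(\lambda s).
\]
Fix $k_0\ge10$ so large that $(V+V_1,f+f_1)$ lies in our neighborhood for all
large $\lambda$. Let $v=v_\lambda$ be a solution as in the definition of $\cB$
for this pair. Thus
\[
(i\partial_t-H)v=\cN_\lambda(v),\qquad
\cN_\lambda(u)=\cN(u)+f_1(|u|^2)u+V_1u.
\]
From now on all constants are independent of $\lambda$.

Let $U=\cM_Nv$ with $\lambda^{1/144}\le N\le\lambda^{1/12}$, and put
$\varrho=|U|^2$. Then $U$ is bounded in $C^{10}$, and $U-v\to0$ in $C^2$ as
$\lambda\to\infty$. Fix $R_1$ so that $\chi$, $\beta(\rho)$ and $\beta(\varrho)$
are supported in $|x|\le R_1$. By \eqref{eq:bad} there is $\delta>0$ such that,
for large $\lambda$ and $|t|\le8\delta$,
\begin{equation}\label{eq:window}
\begin{aligned}
&\beta(\varrho)=1,\quad
\tfrac1{2l}\le|\partial_t\varrho|,\,|\partial_t^2\varrho|,\,|\nabla\varrho|\le C_0
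&&\text{at }x=x_0,\\
&|\nabla\varrho|\ge\tfrac1{2l}&&\text{wherever }|\varrho-s_0|\le3/l.
\end{aligned}
\end{equation}
The next lemma removes the first order effects of the perturbation and isolates
the point source. It is proved in the appendix.

\begin{lemma}\label{lem:corrector}
There are smooth functions $w$ and $S_1$, supported in
$\{|t|\le8\delta,\ |x|\le R_1\}$, such that for all $k$ and $\alpha$
\[
|w|+|(i\partial_t-H)w|\les a,\qquad
\|w\|_{L^\infty H^{-k}}\les\lambda^{-3k/4},\qquad
|\partial_{t,x}^\alpha S_1|\les N^{3|\alpha|}.
\]
For $|t|\le4\delta$ they satisfy
\[
\cN_\lambda(U+w)-\cN(U)-(i\partial_t-H)w=S_1+S_*,
\]
where
\begin{equation}\label{eq:Sstar}
\begin{split}
S_*={}&-2a^2\lambda^{-1}(\varrho U)(t,x_0)\,\psi(y)
\sin\big(\lambda\varrho(t,x_0)+y\cdot\nabla\varrho(t,x_0)\big)\\
&+O\big(a^2\lambda^{-7/4}\la y\ra^{-10}\big).
\end{split}
\end{equation}
\end{lemma}

Write $b=a^2\lambda^{-4}$ for the strength of the source $S_*$. Fix
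$\Theta\in C_c^\infty(0,\infty)$ with $\Theta=1$ on $[1/(2l),C_0]$, and
$\zeta\in C_c^\infty(-1,1)$ with $\zeta=1$ on $[-\frac12,\frac12]$. For
$0<h\le\delta$, and with $S_*$ constructed for $N=\lambda^{1/24}$, let
\[
Z_h=\int\zeta(t/h)\,e^{itH}\Theta(H/\lambda)S_*(t)\,dt.
\]
This is the wave emitted by the source during a time $h$. We bound it from above
using that $v$ does not radiate, and from below by direct computation.

\begin{lemma}\label{lem:upper}
$\|Z_h\|_2\le C_h\,b\lambda^{1/5}$.
\end{lemma}

\begin{proof}
Let $U$ and $w$ be as in Lemma~\ref{lem:corrector}, and put $\tilde v=v-w$. This
function is nonradiating and satisfies \eqref{eq:B}. On bounded sets, the map
$u\mapsto\cN_\lambda(u+w)-\cN(u)$ has Lipschitz constant $O(a\lambda)$. Hence
\begin{equation}\label{eq:tilde}
\begin{aligned}
&(i\partial_t-H)\tilde v=\cN(\tilde v)+S_1+S_2,\\
&S_2=S_*+O(a\lambda|v-U-w|)\quad\text{for }|t|\le4\delta.
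\end{aligned}
\end{equation}
At all times $S_2$ is bounded and supported in $|x|\le R_1$. By
\eqref{eq:Sstar},
\[
\|S_*(t)\|_{15/14}\les a^2\lambda^{-1}\lambda^{-14/5}=b\lambda^{1/5}.
\]

We apply Proposition~\ref{prop:high} in three steps, each time with $k$ so large
that $N^{-k}$ can be ignored. Let
\[
N_0=\lambda^{1/144},\qquad N_1=N_0^6=\lambda^{1/24},\qquad
N_2=N_1^6=\lambda^{1/4},
\]
and $U_i=\cM_{N_i}v$. For $i=0,1$ let $w_i$ be the corrector built from $U_i$.
By its $H^{-k}$ bounds, $\Pi_{\le4N_2}w_i$ is $O(\lambda^{-\infty})$ in
$L^\infty L^2$. All errors below are measured in $L^2_x$, uniformly in the
stated range of $t$.

First, regard the whole perturbation $\cN_\lambda(v)-\cN(v)=O(a)$ as the source
$S_2$. This gives $v-U_i=O(a)$ at all times.

Second, use \eqref{eq:tilde} with $U_i$ and $w_i$, $i=0,1$. By the first step we
may take $\sigma\les a^2\lambda$, and the parameter $N$ of the proposition is
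$N_i^3$. We obtain
\[
v-U_1-w_0=O(a^2\lambda),\qquad v-U_2-w_1=O(a^2\lambda)
\qquad\text{for }|t|\le2\delta.
\]
Subtract these relations and apply $\Pi_{>4N_2}$, which annihilates $U_2-U_1$.
This shows that $w_0-w_1=O(a^2\lambda)$. Therefore $v-U_1-w_1=O(a^2\lambda)$ for
$|t|\le2\delta$.

Third, return to \eqref{eq:tilde} with $U_1$ and $w_1$. Now
$S_2=S_*+O(a^3\lambda^2)$ for $|t|\le2\delta$, and $a^3\lambda^2\le b$. Thus
\begin{equation}\label{eq:third}
\|(1-\cM_{N_2})\tilde v(t)\|_2\les b\lambda^{1/5}\quad\text{for }|t|\le\delta.
\end{equation}

Since $\|\Theta(H/\lambda)\|_{H^{2k}\to L^2}\les\lambda^{-k}$, the operator
$\Theta(H/\lambda)$ maps $\cM_{N_2}\tilde v$, $\cN(\cM_{N_2}\tilde v)$ and $S_1$
to $O(\lambda^{-\infty})$. By \eqref{eq:third}, it maps $\tilde v$ and
$\cN(\tilde v)$ to $O(b\lambda^{1/5})$. Finally, an integration by parts gives
\[
\int\zeta(t/h)e^{itH}\Theta(H/\lambda)\big[\cN(\tilde v)+S_1+S_2\big]\,dt
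=-\frac ih\int\zeta'(t/h)e^{itH}\Theta(H/\lambda)\tilde v\,dt.
\]
Apart from $Z_h$, every term here is $O_h(b\lambda^{1/5})$.
\end{proof}

\begin{lemma}\label{lem:lower}
There are $c,C>0$, independent of $h$, such that along a sequence
$\lambda\to\infty$
\[
\|Z_h\|_2\ge(ch^{1/2}-Ch)\,b\lambda^{1/4}.
\]
\end{lemma}

\begin{proof}
By elliptic regularity and the Gagliardo--Nirenberg inequality,
\[
\|\Theta(H/\lambda)\|_{L^2\to L^\infty}\les\lambda^{3/4},\qquad
\|\nabla\Theta(H/\lambda)\|_{L^2\to L^\infty}\les\lambda^{5/4}.
\]
The error in \eqref{eq:Sstar} has $L^1$ norm $O(b\lambda^{-3/4})$. The main term
has first absolute moment $O(b\lambda^{-1})$ about $x_0$. Since
$\hat\psi(\nabla\varrho(t,x_0))=1$, its integral in $x$ is
\[
\Xi(t)=-2b\,(\varrho U)(t,x_0)\sin\big(\lambda\varrho(t,x_0)\big).
\]
By duality we may therefore replace $S_*(t)$ in $Z_h$ by the point mass
$\Xi(t)\delta_{x_0}$, at the cost of $O(hb\lambda^{1/4})$ in $L^2$. What remains
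is
\[
T(H)\Theta(H/\lambda)\delta_{x_0},\qquad\text{where}\quad
T(\tau)=\int\zeta(t/h)e^{it\tau}\Xi(t)\,dt.
\]

Pass to a sequence along which $\varrho(\cdot,x_0)$ converges in
$C^2([-\delta,\delta])$. By \eqref{eq:window} there is a fixed interval
$I\subset[1/(2l),C_0]$ of length $\ges h$ which, for large $\lambda$, lies in the
range of $|\partial_t\varrho(t,x_0)|$ on $|t|\le h/2$. Let $\tau\in\lambda I$.
Of the two phases $t\tau\pm\lambda\varrho(t,x_0)$, one has no critical point. The
other has exactly one, which is nondegenerate and lies in $|t|\le h/2$.
Stationary phase gives $|T(\tau)|\ges b\lambda^{-1/2}$ for large $\lambda$, with
a constant independent of $h$.

Let $\Theta_1\in C_c^\infty(I)$ satisfy $0\le\Theta_1\le1$, with $\Theta_1=1$ on
the middle half of $I$. By the spectral theorem,
\[
\|T(H)\Theta(H/\lambda)\delta_{x_0}\|_2
\ges b\lambda^{-1/2}\|\Theta_1(H/\lambda)\delta_{x_0}\|_2
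=b\lambda^{1/4}\|\Theta_1(H_\lambda)\delta_0\|_2.
\]
Here $H_\lambda$ is $H/\lambda$ written in the variable $\sqrt\lambda\,(x-x_0)$.
It differs from $-\Delta$ by $O(\lambda^{-1/2})$ as an operator from $H^1$ to
$L^2$. Hence $(H_\lambda+i)^{-1}\to(-\Delta+i)^{-1}$ in norm from $L^2$ to
$H^2$, and by duality from $H^{-2}$ to $L^2$. As $\delta_0\in H^{-2}$, we
conclude that
\[
\|\Theta_1(H_\lambda)\delta_0\|_2\to\|\Theta_1(-\Delta)\delta_0\|_2\ges h^{1/2}.
\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Fix $h$ so small that $ch^{1/2}>Ch$. Then Lemmas~\ref{lem:upper} and
\ref{lem:lower} contradict each other for large $\lambda$. So each of the
countably many closed sets $\cB$ has empty interior, and Lemma~\ref{lem:bad}
finishes the proof.
\end{proof}

\section{Standing waves of equal energy}\label{sec:standing}

We now know that, generically, a localized solution minus its free wave
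approaches a connected set of standing waves of fixed energy. It remains to show
that such a set lies in a single orbit $\{e^{i\theta}Q\}$. We use Sard's theorem
together with the identity
\begin{equation}\label{eq:dE}
dE(Q)=\omega\,d\|Q\|_2^2,
\end{equation}
which holds at every solution of \eqref{eq:Q}. For $p=(V,f)\in\cP$ let
$E_p(Q)=\int V|Q|^2+F(|Q|^2)\,dx$. This is linear in $p$ and smooth in
$Q\in H^2$.

\begin{lemma}\label{lem:finite}
Let $p,p_1,p_2\in\cP$. The standing waves of all the equations with coefficients
$p+s_1p_1+s_2p_2$, $s\in\R^2$, are covered by countably many images of smooth
maps from finite dimensional manifolds to $H^2$.
\end{lemma}

\begin{proof}
Consider a smooth map between separable Hilbert spaces whose derivative is
Fredholm. Near any zero, compose it with the projection onto the range of its
derivative at that zero. The result is a submersion, whose zero set is a finite
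dimensional manifold. Countably many such manifolds cover the zero set of the
original map.

For $\omega<0$ we apply this to \eqref{eq:Q}, viewed as a map of
$(Q,\omega,s)\in H^2\times(-\infty,0)\times\R^2$ into $L^2$. Its derivative in
$Q$ is $-\Delta-\omega$ plus a compact operator.

For $\omega=0$ we use instead
$\cZ=\{Q:\la x\ra^j\nabla^jQ\in L^2,\ j\le2\}$. The Laplacian is Fredholm from
$\cZ$ to $\la x\ra^{-2}L^2$, see \cite{McO}. Since
$\cZ\subset\la x\ra^{-3/2}L^\infty$, the map $\cN$ is smooth between these
spaces, and $L$ and $\cN'(Q)$ are compact. It remains to check that a solution
$Q\in H^1$ with $\omega=0$ lies in $\cZ$. On distant annuli $f(|Q|^2)$ is small
in $L^{3/2}$. So Caccioppoli's inequality bounds
$R\|\nabla Q\|_{L^2(|x|\sim R)}$ by the $L^2$ norm of $Q$ on a slightly larger
annulus. Thus $\la x\ra\nabla Q\in L^2$ and $\la x\ra Q\in L^6$. The equation
gives $\la x\ra^2\Delta Q\in L^2$, and interior estimates give $Q\in\cZ$.
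\end{proof}

\begin{prop}\label{prop:triple}
For $(V,f)$ in a dense $G_\delta$ subset of $\cP$ there are no three solutions
$(Q_i,\omega_i)$ of \eqref{eq:Q}, with equal energies and pairwise distinct
moduli $|Q_i|$, such that either
\begin{enumerate}
\item[(a)] all $\omega_i$ are negative and the masses are equal, or
\item[(b)] all $\omega_i$ are zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\cP_1\subset\cP$ consist of the pairs $(V,0)$, with $V$ in a countable dense
subset of $C_c^\infty$, and of the pair $(0,f)$ with $f(s)=s$. For any such
triple there are $p_1,p_2\in\cP_1$ for which the matrix
\[
\mathbf A=\big(E_{p_j}(Q_i)-E_{p_j}(Q_3)\big)_{i,j=1,2}
\]
is invertible. Otherwise there would be numbers $c_i$, not all zero, with
\[
\sum c_i=0,\qquad\sum c_i|Q_i|^2=0,\qquad\sum c_i\int|Q_i|^4=0.
\]
One of the densities would be a convex combination of the other two. By strict
convexity of the square, two of the densities would then coincide.

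Fix $p_1,p_2\in\cP_1$, integers $M,R_0$, and one of the cases (a), (b). Let $\cC$
be the set of $(V,f)$ which admit a triple obeying \eqref{eq:class} and
$|\det\mathbf A|\ge1/M$, with $-M\le\omega_i\le-1/M$ in case (a). It suffices to
show that $\cC$ is closed and has empty interior.

Along a convergent sequence in $\cC$, the $Q_i$ are precompact in $L^4$ by
\eqref{eq:ext2}. Passing to a subsequence, they converge weakly in $H^1$ to
solutions of the limit equation. The identity
\begin{equation}\label{eq:pairing}
\|\nabla Q\|_2^2-\omega\|Q\|_2^2=-\la LQ,Q\ra-\int f(|Q|^2)|Q|^2\,dx
\end{equation}
then gives convergence in $H^1$ in case (a), and in $\dot H^1$ in case (b). So
$\cC$ is closed.

Now fix $p\in\cP$. We show that the set of $s\in\R^2$ with
$p+s_1p_1+s_2p_2\in\cC$ has measure zero. Let $Q_1,Q_2,Q_3$ range independently
over three of the finite dimensional families of Lemma~\ref{lem:finite}. In case
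(a), restrict to nonzero $Q_i$ and replace $Q_i$ by $Q_i\|Q_3\|_2/\|Q_i\|_2$.
This does not change the triples of interest. Equality of the three energies is
a linear system for $s$ with matrix $\mathbf A$. Where $\det\mathbf A\ne0$, it
defines $s$ as a smooth function of the parameters. At a triple of interest,
differentiation and \eqref{eq:dE} give
\[
\mathbf A\,ds=-\begin{pmatrix}\omega_1-\omega_3\\ \omega_2-\omega_3\end{pmatrix}
d\|Q_3\|_2^2.
\]
So $ds$ has rank at most one there, and Sard's theorem proves the claim.
\end{proof}

\begin{lemma}\label{lem:modulus}
Modulo constant phases, the standing waves with a given modulus form a discrete
set in $\dot H^1\cap L^4$.
\end{lemma}

\begin{proof}
Let $Q\ne0$ be one of them and $\rho=|Q|^2$. They are all eigenfunctions of
$H+f(\rho)$, so their span has finite dimension. On this span, the supremum of
$|\cdot/Q|$ over $\{Q\ne0\}$ is a norm. So if $Q'$ is another one, close to $Q$,
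then $Q'=e^{i\theta}Q$ with $\theta$ smooth on $\{Q\ne0\}$ and $|\theta|\le1$.

The current $j={\rm Im}(\overline Q\nabla Q)-A\rho$ is divergence free, and so is
the current $j'$ of $Q'$. Their difference is $\rho\nabla\theta$. Testing it
against the gradient of $\theta\rho/(\rho+\tau)\in H^1$, with $\tau>0$, gives
\[
\int\frac{\rho^2|\nabla\theta|^2}{\rho+\tau}\,dx
=-\int\theta\,(j'-j)\cdot\frac{\tau\nabla\rho}{(\rho+\tau)^2}\,dx
\les\int\frac{\tau\rho\,(|\nabla Q|^2+|\nabla Q'|^2)}{(\rho+\tau)^2}\,dx.
\]
The right-hand side tends to zero with $\tau$. So $Q'$ is a constant multiple of
$Q$ on an open set. The two then have the same eigenvalue, and by unique
continuation they are proportional everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cP_0$ be the intersection of the sets in Theorem~\ref{thm:rigid} and
Proposition~\ref{prop:triple}. By Lemma~\ref{lem:defoc} we may assume that $u$ is
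localized. Let $\Omega$ be the set of limit points of $u(t)-e^{it\Delta}u_+$ in
$\dot H^1\cap L^4$ as $t\to\infty$, taken modulo constant phases. By
Proposition~\ref{prop:compact} and Theorem~\ref{thm:rigid} it is nonempty,
compact and connected. It consists of standing waves of energy
$e=E(u)-\|\nabla u_+\|_2^2$.

Suppose that $\Omega$ has more than one point. By Lemma~\ref{lem:modulus}, any
connected subset with more than one point contains infinitely many distinct
moduli. If all elements of $\Omega$ solve \eqref{eq:Q} with $\omega=0$, this
contradicts Proposition~\ref{prop:triple}(b).

Otherwise $\Omega$ contains some $Q\ne0$ with $\omega<0$. By \eqref{eq:Q},
$\omega$ depends continuously on $Q\ne0$. In a compact connected metric space
with more than one point, every nonempty open set contains a connected set with
more than one point. We thus find such a set $\Omega'\subset\Omega$ on which
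$Q\ne0$ and $\omega<0$. By \eqref{eq:pairing} the mass is continuous on
$\Omega'$.

We claim that the mass is constant there. At a point of $\Omega'$, the derivative
of $E(\tau Q)$ at $\tau=1$ is $2\omega\|Q\|_2^2\ne0$. So in an $H^2$
neighborhood there is a smooth function $\tau(Q)$ with $E(\tau(Q)Q)=e$, which
equals one when $E(Q)=e$. Consider $\|\tau(Q)Q\|_2^2$ on the families of
Lemma~\ref{lem:finite}. By \eqref{eq:dE}, the points of $\Omega'$ are critical
for this function. By Sard's theorem the masses on $\Omega'$ form a null set, and
the claim follows from connectedness. This contradicts
Proposition~\ref{prop:triple}(a).

Hence $\Omega$ is the orbit of a single $Q$. If $Q\ne0$, choose a Schwartz
function $\phi$ with $\la Q,\phi\ra=1$, and for large $t$ let $-\theta(t)$ be a
continuous argument of $\la u(t),\phi\ra$. Then \eqref{eq:resolution} holds for
$p=4$, and for the other $p$ by interpolation. The equation gives
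$i\frac d{dt}\la u,\phi\ra=\omega\la u,\phi\ra+o(1)$, so $\theta'\to\omega$. If
$Q=0$ we take $\theta=\omega=0$. The energy identity is \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:scatter}]
Since $f\ge0$ and $\omega\le0$, \eqref{eq:pairing} forces $Q=0$. Thus
$\|u(t)\|_4\to0$. The operator $H$ has no eigenvalues, and zero is not a
resonance. Under these conditions Theorem~1.1 of \cite{EGS} gives
$\|e^{-itH}\phi\|_{L^{8/3}L^4}\les\|\phi\|_2$. With the Christ--Kiselev lemma
\cite{CK}, the norm $Y$ of $u$ in $L^{8/3}([T,T'];L^4)$ therefore satisfies
\[
Y\les\|u\|_2+Y^{5/3}\sup_{t\ge T}\|u(t)\|_4^{4/3}.
\]
For large $T$, continuity in $T'$ shows that $u\in L^{8/3}L^4$. Hence
$e^{itH}u(t)$ converges in $L^2$. By asymptotic completeness for the short-range
operator $H$, so does $e^{-it\Delta}u(t)$. Its convergence in $\dot H^1$ is part
of Theorem~\ref{thm:main}.
\end{proof}

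\section{Appendix: construction of the correctors}

We prove Lemma~\ref{lem:corrector}. The corrector is the sum of a WKB expansion
$w'$ for the ripple and a concentrated term $w''$ for the bump. Let
$\Lambda=N^3\le\lambda^{1/4}$. On $|t|\le8\delta$, call a function of $(t,x)$
{\em slow} if its derivatives of each order $j\ge0$ are $O(\Lambda^j)$. The
function $U$ and its first two derivatives are slow. Write
$\cN_1(u)=f_1(|u|^2)u$.

\medskip{\em The ripple.}
We consider profiles $W(t,x,\theta)$ which are $2\pi$-periodic in $\theta$ and
supported where $\varrho(t,x)\in{\rm supp}\,\beta$. By \eqref{eq:window},
$|\nabla\varrho|^{-2}$ is slow on this set. A profile has {\em order $j$} if
\[
|\partial_\theta^k\partial_{t,x}^\alpha W|\les a\lambda^{-j}\Lambda^{|\alpha|}
\quad\text{for all }k,\alpha.
\]
The chain rule gives
\[
(i\partial_t-H)\big[W(t,x,\lambda\varrho)\big]
=\big(\lambda^2|\nabla\varrho|^2\partial_\theta^2W+\cD W\big)(t,x,\lambda\varrho),
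\]
where
\[
\cD=i\partial_t-H+\lambda\big(2\nabla\varrho\cdot\nabla+\Delta\varrho
+i\partial_t\varrho-2iA\cdot\nabla\varrho\big)\partial_\theta.
\]
This operator lowers the order by at most $\frac54$. Put
\begin{align*}
\cE(W)={}&\cN(U+W)-\cN(U)\\
&+a\,\beta(|U+W|^2)\cos\big(\theta+\lambda(|U+W|^2-\varrho)\big)(U+W).
\end{align*}
At $\theta=\lambda\varrho$ this equals $(\cN+\cN_1)(U+W)-\cN(U)$. If $W$ has
order $2$, then $\cE(W)$ is a profile of order $0$. If $W$ and $W'$ have order
$2$ and their difference has order $j$, then $\cE(W)-\cE(W')$ has order $j$,
since $a\lambda\le1$.

Let $\partial_\theta^{-2}$ remove the mean in $\theta$ and then invert
$\partial_\theta^2$ on functions of mean zero. Define $W_0=0$ and
\[
W_{n+1}=\lambda^{-2}|\nabla\varrho|^{-2}\,\partial_\theta^{-2}
\big(\cE(W_n)-\cD W_n\big).
\]
By induction $W_n$ has order $2$, and $W_{n+1}-W_n$ has order $2+\frac34n$. Let
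$S_1$ be the mean in $\theta$ of $\cE(W_n)-\cD W_n$, which is slow. Then
\[
\cE(W_n)-\cD W_n-\lambda^2|\nabla\varrho|^2\partial_\theta^2W_n
=S_1+\lambda^2|\nabla\varrho|^2\partial_\theta^2(W_{n+1}-W_n).
\]
For a large fixed $n$, the function $w'=W_n(t,x,\lambda\varrho)$ thus satisfies
$|w'|\les a\lambda^{-2}$ and
\begin{equation}\label{eq:ripple}
(\cN+\cN_1)(U+w')-\cN(U)-(i\partial_t-H)w'=S_1+O(a^2\lambda^{-20}).
\end{equation}
Since $W_n$ has mean zero, we can integrate by parts along
$\nabla\varrho/(\lambda|\nabla\varrho|^2)$ when pairing $w'$ with a test
function. Each step gains $\Lambda/\lambda$ and costs at most one derivative of
the test function. Hence $\|w'\|_{H^{-k}}\les\lambda^{-3k/4}$.

\medskip{\em The bump.}
A {\em bump of order $j$} is a finite sum of terms
$a\lambda^{-j}c(t,x)\psi_1(y)$. Here $c$ is slow and supported in
${\rm supp}\,\chi$, and $\psi_1$ is a real Schwartz function, independent of
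$\lambda$, with $\hat\psi_1\in C_c^\infty(\R^3\setminus\{0\})$. The Laplacian is
invertible on this class of functions $\psi_1$. The real-linear operator
$i\partial_t-H-\cN'(U)$ maps such a term to
$a\lambda^{2-j}c\,(\Delta\psi_1)(y)$ plus a bump of order $j-\frac54$. So a bump
of order $j$ is the image of a bump of order $j+2$, up to a bump of order
$j+\frac34$. The function $V_1U$ is a bump of order $0$. After finitely many
steps we obtain a bump $w''$ of order $2$ with
\begin{align}
&(i\partial_t-H)w''=\cN'(U)w''+V_1U+O(a^2\lambda^{-20}),\label{eq:bump}\\
&w''=a\lambda^{-2}\chi U\psi(y)+O\big(a\lambda^{-11/4}\la y\ra^{-12}\big).
\label{eq:bumplead}
\end{align}
Each $\psi_1$ is a sum of $k$-th derivatives of Schwartz functions, so
$\|w''\|_{H^{-k}}\les\lambda^{-3k/4}$.

\medskip{\em The interaction.}
Let $w=w'+w''$. The second derivatives of $\cN+\cN_1$ are bounded on bounded
sets, because $a\lambda^2\le1$. Taylor's formula, \eqref{eq:ripple} and
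\eqref{eq:bump} give
\begin{multline*}
\cN_\lambda(U+w)-\cN(U)-(i\partial_t-H)w-S_1\\
=\cN_1'(U)w''+V_1w+O\big((|w'|+|w''|)|w''|\big)+O(a^2\lambda^{-20}).
\end{multline*}
All terms are supported in $|x|\le R_1$, and all those on the right except the
first are $O(a^2\lambda^{-2}\la y\ra^{-10})$. The first is
\[
\cN_1'(U)w''=-2a\lambda\,\beta(\varrho)\sin(\lambda\varrho)\,
{\rm Re}(\overline Uw'')\,U+O(a|w''|).
\]
Insert \eqref{eq:bumplead}, freeze the coefficient
$\chi\beta(\varrho)\varrho U$ at $x_0$, and use
\[
\lambda\varrho(t,x)=\lambda\varrho(t,x_0)+y\cdot\nabla\varrho(t,x_0)
+O(\lambda^{-1}|y|^2).
\]
This yields \eqref{eq:Sstar}. Finally, multiply $w$ and $S_1$ by a smooth
function of $t$ which is supported in $|t|<8\delta$ and equals one for
$|t|\le4\delta$. The bound on $(i\partial_t-H)w$ follows from the orders of
$W_n$ and $w''$. This completes the proof of Lemma~\ref{lem:corrector}.\qed

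\end{document}
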